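# A Stroock–Varadhan theorem for fractional diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove uniqueness in law for stochastic Volterra equations with fractional kernel when the diffusion matrix is elliptic and merely continuous. The result holds for every Hurst index $H\in(0,1)$ and in every dimension. It extends the Lévy characterization of fractional Brownian motion to state-dependent variation: a martingale property and a weighted quadratic variation determine the law.

## 1. Introduction

Lévy's theorem identifies Brownian motion by a martingale property and its quadratic variation. Stroock and Varadhan [SV] showed that these two data still determine the law when the quadratic variation is $\int a(s,X_s)\,ds$, with $a$ continuous and elliptic. Mishura and Valkeila [MV], and then Hu, Nualart and Song [HNS], extended Lévy's theorem to fractional Brownian motion. We extend the theorem of Stroock and Varadhan.

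Fix $H\in(0,1)$, $d\ge1$ and $T>0$. Put $K(t)=t^{H-1/2}/\Gamma(H+\frac12)$ for $t>0$ and $K(t)=0$ otherwise. For $g\in C([0,T];\mathbb R^d)$ consider
$$X_t=g(t)+\int_0^tK(t-s)\big(b(s,X_s)\,ds+dM_s\big),\qquad \langle M\rangle_t=\int_0^ta(s,X_s)\,ds. \tag{1.1}$$
A weak solution consists of a continuous adapted process $X$ and a continuous local martingale $M$ satisfying (1.1). Equivalently, $dM=\sigma(s,X_s)\,dW$ with $\sigma\sigma^\top=a$.

**Assumption (A).** The functions $a,b$ are Borel, and $a$ is symmetric positive definite. The functions $a,a^{-1},b$ are bounded on compact subsets of $[0,T]\times\mathbb R^d$. For every $x$, $\sup_t|a(t,y)-a(t,x)|\to0$ as $y\to x$.

**Theorem 1.** Under (A), uniqueness in law holds for (1.1). If $a,a^{-1},b$ are bounded, a weak solution exists.

Let $c_H=\int_{\mathbb R}(K(x+1)-K(x))^2dx$.

**Theorem 2.** Assume (A) with $b=0$. Let $g$ be an $\mathcal F_0$-measurable continuous curve that is $C^1$ on $(0,T]$. A continuous adapted process $X$ solves (1.1) if and only if:

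1. there is a continuous local martingale $M$ with $M_0=0$ and $\int_0^t(X_s-g(s))\,ds=\int_0^tK(t-s)M_s\,ds$ for all $t$;
2. for $0<s<t<T$, in probability as $h\downarrow0$,
$$h^{-2H}\int_s^t(X_{u+h}-X_u)^{\otimes2}du\longrightarrow c_H\int_s^ta(u,X_u)\,du .$$

These two properties determine the conditional law of $X$ given $\mathcal F_0$.

For $a=c_H^{-1}I$ and $g$ the history term of the Mandelbrot–Van Ness representation, $X$ is fractional Brownian motion. This case is the Riemann–Liouville counterpart of the theorem of [MV].

### Previous results

Weak existence for continuous coefficients is known [ACLP]. The new assertion is uniqueness. To my knowledge, the best earlier results beyond Lipschitz or nearly Lipschitz coefficients are the following.

- For $d=1$ and $H<\frac12$, Mytnik and Salisbury [MS] proved pathwise uniqueness when $\sigma$ is $\gamma$-Hölder with $\gamma>1/(2H+1)$; see also [PS]. Examples with degenerate $\sigma$ show that this exponent cannot be lowered [XZ, Hub].
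- For elliptic $\sigma$, any $d$ and $H\le\frac12$, Hamaguchi [Ham] proved uniqueness in law under the same condition $\gamma>1/(2H+1)$. He suggested that it might be weakened or dropped, in view of [SV]. His theorem also covers other kernels, which we do not treat.
- For affine coefficients, uniqueness in law follows from explicit transforms [ALP].
- For the related scalar stochastic heat equation, Han [Han] recently proved uniqueness in law for nondegenerate coefficients of any positive Hölder exponent. His expansion has a depth that diverges as the exponent tends to zero.

Theorem 1 removes Hamaguchi's condition and needs no Hölder or Dini modulus. Continuity cannot be replaced by measurability, already for $H=\frac12$ and $d\ge3$ [Na].

### Method

The classical proof uses Calderón–Zygmund estimates. Here the state is a whole curve, and we use martingale square functions instead. We compare an arbitrary solution with the solution for a nearby Lipschitz coefficient. Let $\eta$ be the distance between the coefficients, and let $\delta_*$ be the largest discrepancy between their expected time-averaged covariances.

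Sections 3 and 4 show that $\delta_*$ controls the difference of the laws. Sections 5 and 6 prove $\delta_*\le\eta+\frac12\delta_*$ when $a$ has small oscillation. The difficulty is that errors arise at infinitely many scales. We split each into a quadratic part, which is summable by martingale orthogonality, and a spatial derivative, which averages out over coarser scales.

Using the forward curve as the state follows Viens and Zhang [VZ]. Freezing the covariance at its conditional expectation is in the spirit of Alòs [Al].

## 2. Setting

Fix a Borel matrix function $c^0(t)$ with $\Lambda^{-1}I\le c^0\le\Lambda I$. Until Section 7, $a$ is Borel, Lipschitz in $x$ uniformly in $t$, and
$$|a(t,x)-c^0(t)|\le\varepsilon .$$
Matrices carry the Frobenius norm and inner product $A:B$. Constants in $\lesssim$ depend only on $H,d,\Lambda$ and on any moment exponent present. **They do not depend on $T$ or on the Lipschitz constant of $a$.** The numbers $\varepsilon$ and $\theta$ are small, depending only on $H,d,\Lambda$.

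### Controls

A *control from* $z=(s,g)$ is a continuous martingale $M$ on $[s,T]$ with $d\langle M\rangle=\alpha\,dt$, where $\alpha$ is predictable and $|\alpha-c^0|\le\varepsilon$. Put
$$g_p(t)=g(t)+\int_s^{p\wedge t}K(t-q)\,dM_q,\qquad X_t=g_t(t),\qquad \xi(p,t)=E[\alpha_t\mid\mathcal F_p].$$
By Kolmogorov's criterion, $p\mapsto g_p$ is Hölder continuous in the supremum norm, with all moments bounded uniformly over controls. When conditioning we work on path space. Conditional laws and concatenations of controls are controls.

We use two special controls.

- A deterministic $\alpha=c$ is called a *profile*. It defines the Gaussian operator $N^c_{s,t}F(g)=EF(g_t)$.
- The choice $\alpha_t=a(t,X_t)$ is well posed by the Lipschitz theory, with Lipschitz dependence on $g$ in every $L^n$. It defines a Markov family $Q_{s,t}$.

Write $a_t(g)=a(t,g(t))$ and $v(s,t,\cdot)=Q_{s,t}a_t$. For $\eta>0$, let $\mathcal P(z)$ be the set of controls from $z$ with $|\alpha_t-a(t,X_t)|\le\eta$.

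If $\Psi$ is bounded and Lipschitz, then $\Psi^*(s,g)=\sup_{\text{controls}}\|\Psi(g_\tau)\|_n$ is Lipschitz in $g$. Choosing nearly optimal controls on a countable partition gives the *tower property* $\|\Psi^*(p,g_p)\|_n\le\Psi^*(s,g)$ for $s\le p\le\tau$. We use it without further comment.

### Directions

Write $\mathcal Kh=K*h$, $K_p=K(\cdot-p)$, and
$$\psi_{p,r}(t)=r\,(r+t-p)^{-3/2}1_{t\ge p},\qquad\text{so that }\|\psi_{p,r}\|_2^2=\tfrac12 .$$

**(D1)** For $I=[p,q]$ there are $e_I,e'_I$ with $|e_I|+|e_I'|\lesssim\psi_{p,|I|}$ such that, on $[q,\infty)$,
$$\mathcal Ke_I=|I|^{1/2}K_p,\qquad \mathcal Ke_I'=|I|^{3/2}K_p' .$$
For non-overlapping intervals, $\|\sum z_Ie_I\|_2^2\lesssim\sum|z_I|^2$.

To see this, take a smooth $\chi$ equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,\infty)$. The fractional derivative $e=D^{H+1/2}(\chi K)$ is smooth, and $\mathcal Ke=\chi K$. Since $D^{H+1/2}K=0$ on $(0,\infty)$, for $t\ge1$ the function $e(t)$ is a constant multiple of $\int(t-u)^{-H-3/2}((1-\chi)K)(u)\,du$. Translate and rescale $e$ and $e'$.

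The last assertion follows by duality from $|\langle h,e_I\rangle|^2\lesssim\int_I(h^*)^2$, where $h^*$ is the Hardy–Littlewood maximal function.

**(D2)** If $\ell\in C^2([q,t])$ and $t-q\asymp r$, then $\ell=\mathcal Kh$ on $[q,t]$ for some $h$ supported in $[q-r,t]$ with
$$|h|\lesssim r^{-H-1/2}\sup\big(|\ell|+r|\ell'|+r^2|\ell''|\big).$$
Indeed, extend $\ell$ so that it vanishes near $q-r$, and let $h$ be the fractional integral of $\ell''$ of order $\frac32-H$.

### Test functions

Let $\mathcal T_s$ be the class of functions $F$ of $g|_{[s,T]}$ with two properties.

- The map $h\mapsto F(g+\mathcal Kh)$ extends to an entire function $F(g;h)$ on $L^2([s,T];\mathbb C^d)$.
- $F(g;h)$ is bounded and Lipschitz in $g$, uniformly for $h$ in bounded sets.

For $h$ defined on a larger interval, $F(g;h)$ means $F(g;h1_{[s,T]})$. Matrix-valued functions are treated entrywise. We write $\partial_\ell F$ for the gradient at $z=0$ of $z\mapsto F(g+z\ell)$, $z\in\mathbb R^d$.

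For complex $h$ put
$$\mathcal E^h_{s,t}=\exp\Big(\int_s^th\cdot\alpha^{-1}dM-\frac12\int_s^th\cdot\alpha^{-1}h\,dq\Big),\qquad \|\mathcal E^h_{s,t}\|_n\le e^{C_n\|h\|_2^2}.$$
Adding $\mathcal Kh$ to the curve is the same as adding the drift $h$ to $M$. So Girsanov's theorem gives, for $R=Q$ or $R=N^c$ and $F\in\mathcal T_t$,
$$(R_{s,t}F)(g;h)=E^R\big[\mathcal E^h_{s,t}F(g_t;h)\big]. \tag{2.1}$$
Hence $R_{s,t}\mathcal T_t\subset\mathcal T_s$. The Lipschitz constant of $(R_{s,t}F)(\cdot;h)$ is at most $C_{a,T}\,e^{C\|h\|_2^2}$ times the bounded-Lipschitz norm of $F(\cdot;h)$. Here $C$ depends only on $H,d,\Lambda$.

Let $\Psi\in\mathcal T_t$ and $\Phi_p=N^c_{p,t}\Psi$. This function depends only on $g|_{[t,T]}$, so $\partial_{K_p}\Phi_p$ is $(t-p)^{-1/2}$ times its $h$-derivative along $e_{[p,t]}$. Use the Lipschitz bound for one derivative and Cauchy's estimate for the other. This gives
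$$|\partial_{K_p}^2\Phi_p|\le C_{\Psi,T}\,(t-p)^{(H\wedge\frac12)-1}. \tag{2.2}$$
For every control we have Itô's formula
$$d\Phi_p(g_p)=\partial_{K_p}\Phi_p(g_p)\cdot dM_p+\tfrac12(\alpha_p-c_p):\partial^2_{K_p}\Phi_p(g_p)\,dp. \tag{2.3}$$
Indeed, for $p\le t-\rho$ write $K_p=\mathcal Kh_p$ on $[t,T]$, with $h_p\in L^2([t-\rho,T])$ constructed as in (D2). Then (2.3) is the usual formula for a smooth function of the Hilbert-valued martingale $\int h_p\,dM_p$. By continuity and (2.2), it may be integrated in expectation up to $p=t$.

Our main estimate is the following.

**Theorem 3.** Let $F\in\mathcal T_\tau$, $s\le\tau$ and $P\in\mathcal P(s,g)$. Then
$$|E_PF(g_\tau)-Q_{s,\tau}F(g)|\le C\,\eta\,(1+|\log\eta|),$$
where $C$ depends only on $F,T,H,d,\Lambda$.

## 3. Hessian estimates

Fix *data* $(F,\tau,r)$, with $F\in\mathcal T_\tau$ and $r>0$, and fix a profile $c$. Put
$$u(s)=Q_{s,\tau}F,\qquad G(t,s)=\tfrac12\partial^2_{K_t}N^c_{t,s}u(s)\in\mathcal T_t,$$
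$$\|F\|_{z,n}=\sup_{\text{controls from }z}\Big\|\sup_{|h|\le\psi_{\tau,r}}|F(g_\tau;h)|\Big\|_n,\qquad \|F\|_z=\|F\|_{z,2}.$$
By (2.3), every control from $(t,g)$ satisfies
$$E\,u(s)(g_s)-N^c_{t,s}u(s)(g)=\int_t^sE\big[(\alpha_p-c_p):G(p,s)(g_p)\big]dp. \tag{3.1}$$
Call $h$ *admissible* if $\|h\|_2\le1$ and $|h|\le\frac12\psi_{\tau,r}$ on $[\tau,T]$.

**Lemma 3.1.** If $\tau-64r\le t<s\le\tau-r$ and $h$ is admissible, then
$$|G(t,s)(g;h)|\lesssim r^{-1}\Big(\frac r{s-t}\Big)^{1/12}\|F\|_{(t,g)} .$$

*Proof.* Scale to $r=1$ and put $\tau_n=\tau-\frac12-2^{-n-1}$. Given $t<s\le\tau_n$, let $s_k=(t+2^k(s-t))\wedge\tau_{n+1}$. Applying (3.1) to $Q$ on each $[s_k,s_{k+1}]$ gives
$$G(t,s)=G(t,\tau_{n+1})+\sum_k\tfrac12\partial^2_{K_t}N^c_{t,s_k}\int_{s_k}^{s_{k+1}}Q_{s_k,p}\big[(a_p-c_p):G(p,s_{k+1})\big]dp .$$
Start with $n=0$ and substitute this identity into itself, increasing $n$ by one each time.

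Write each operator $\partial^2_{K_t}N^c_{t,s'}$ as $|I|^{-1}$ times a Cauchy integral over shifts $ze_I$, where $I=[t,s']$ and $|z|\le\theta$. Such a shift vanishes before $t$, so it does not alter earlier Girsanov factors. By (2.1), each resulting term is an expectation under a single control that alternates between $N^c$ and $Q$. It carries the single weight $\mathcal E^{\tilde h}$, where $\tilde h=h+\sum_iz_ie_{I_i}$.

At depth $n$ there are at most $n+1$ intervals $I_i$. They do not overlap, and they lie in $[\tau-64,\tau-\frac12]$. Thus (D1) gives $\|\tilde h\|_2^2\lesssim1+n$. On $[\tau,T]$ we have $\sum_i|e_{I_i}|\lesssim\sum_i|I_i|\,\psi_{\tau,1}$, so $|\tilde h|\le\psi_{\tau,1}$ there if $\theta$ is small.

In a term ending with $G(p,\tau_{n+1})$, the last interval has length at least $2^{-n-2}$. By Cauchy–Schwarz, the weighted expectation of $|G(p,\tau_{n+1})|$ is therefore at most $C^{n+1}\|F\|_{(t,g)}$. Each preceding substitution acts on bounds that depend on $\rho=s-t$ by
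$$\phi\longmapsto C\varepsilon\sum_{k\ge0}(2^k\rho)^{-1}\int_0^{2^k\rho}\phi .$$
This maps $\rho^{-\gamma}$ to $C_\gamma\varepsilon\rho^{-\gamma}$ for each $\gamma\in(0,1)$. With $\gamma=1/12$ and $\varepsilon$ small, the terms sum to the stated bound.

For the unexpanded remainder at depth $n$, use the proof of (2.2) and the Lipschitz bound after (2.1). Its weighted expectation is at most $C_{F,a,T}\,C^n\rho^{(H\wedge\frac12)-1}$ before the $n$ substitutions are applied. Afterwards it is $O((C\varepsilon)^n)$, which tends to zero. ∎

For the rest of this section let $\tau-64r\le p\le t<s\le\tau-r$, and put
$$G=G(t,s),\qquad G^p=N^c_{p,t}G,\qquad W=r^{-1}\Big(\frac r{s-t}\Big)^{1/3},\qquad z=(p,g).$$

**Lemma 3.2.**

(a) If $h$ is admissible, then $|G^p(g;h)|\lesssim W\|F\|_z$.

(b) If $|h|\le\psi_{t,r'}$ with $r'\le r/4$, then $|G^p(g;h)-G^p(g)|\lesssim W(r'/r)^{1/4}\|F\|_z$.

(c) For $h$ as in (b), $q\in[p,t]$, $n\ge2$ and any control from $z$,
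$$\|G^q(g_q;h)-G^p(g;h)\|_n\lesssim W\big((t-p)/r\big)^{1/4}\|F\|_{z,n}.$$

(d) If $s-t\ge r$, then $|G^p(g)-G(p,s)(g)|\lesssim r^{-2}(t-p)\|F\|_z$.

*Proof.* Put $\rho=s-t$ and $w=r^{-1}(r/\rho)^{1/12}$. Lemma 3.1 and (2.1) give (a) with $w$ in place of $W$. Since
$$w\min\big(1,(x/\rho)^{1/2}\big)\le W(x/r)^{1/4},$$
we may assume that $r'/\rho$ is small in (b) and that $t-p\le\rho$ in (c).

(b) We have $\int|h|\lesssim r'^{1/2}$. Replace the part of $h$ on $[t,t+\rho/2]$ by $\int_t^{t+\rho/2}h(q)(s-q)^{-1/2}e_{[q,s]}\,dq$. This does not change $\mathcal Kh$ on $[s,T]$, so it does not change $G^p(g;h)$. The new direction is bounded by $C(r'/\rho)^{1/2}\psi_{t,\rho}$. Apply the Schwarz lemma.

(c) Cauchy's estimate along $e_{[q,s]}$ gives $|\partial^i_{K_q}G^q(g;h)|\lesssim w\rho^{-i/2}\|F\|_{(q,g)}$ for $i=1,2$. Apply (2.3) and the Burkholder–Davis–Gundy inequality.

(d) Differentiate $\partial^2_{K_q}N^c_{p,s}u(s)$ in $q\in[p,t]$. Bound the derivative by (2.1) and Cauchy's estimate along $e_{[q,s]}$ and $e'_{[q,s]}$. ∎

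**Lemma 3.3.** Let $p=p_0<p_1<\cdots\uparrow t$ with $t-p_i\le2^{1-i}(t-p)$. Suppose $|h|\lesssim(t-p)^{-1/2}$ on $[p,t]$ and $|h|\le\psi_{t,r'}$ on $[t,T]$, where $r'\le r/4$. For any control from $z$ and any matrix $\gamma$,
$$\big|E\big[\mathcal E^h_{p,t}\,(\alpha_t-c_t):(G(g_t;h)-\gamma)\big]\big|\lesssim L\sum_{i\ge0}2^{-i/4}\|\xi(p_i,t)-c_t\|_2,$$
where $L=|\gamma-G^p(g)|+W\big((t-p+r')/r\big)^{1/4}\|F\|_{z,4}$.

*Proof.* Put $Z_i=\mathcal E^h_{p,p_i}\big(G^{p_i}(g_{p_i};h1_{[t,T]})-\gamma\big)$ and $Z_{-1}=0$. Lemma 3.2(b,c) and the bound $\|\mathcal E^h_{p,p_i}-\mathcal E^h_{p,p_{i-1}}\|_4\lesssim2^{-i/2}$ give $\|Z_i-Z_{i-1}\|_2\lesssim2^{-i/4}L$. The expectation in question equals $\sum_iE[(\xi(p_i,t)-c_t):(Z_i-Z_{i-1})]$. ∎

## 4. Reduction to averaged covariances

Define
$$\delta_*=\sup\Big|\frac1{s'-s}\int_s^{s'}\big(E_P\alpha_t-v(s,t,g)\big)dt\Big|\le2\varepsilon,$$
where the supremum is over $s<s'\le T$, all $g$, and $P\in\mathcal P(s,g)$.

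**Chains.** A *grid with origin $s$* consists of the intervals $s+r_k[n,n+1)$, where $r_k=2^{-k}r_0$, $k\in\mathbb Z$ and $n\ge0$. For $t>s$, let $I_k(t)$ be the interval of level $k$ containing $t$. Let $k(t)$ be the level with $t-s\in[r_k,2r_k)$. The *chain* of $t$ is the sequence $t_k=\inf I_k(t)-r_k$, $k\ge k(t)$. It satisfies
$$t_{k(t)}=s,\qquad r_k\le t-t_k<2r_k,\qquad t_{k+1}-t_k\in\{r_k/2,\,r_k\}.$$
If $t_k<p<t_k+2r_k$, then $t_k$ also belongs to the chain of $p$.

For $P\in\mathcal P(s,g)$ put
$$\delta_k(t)=\frac1{r_k}\int_{I_k(t)}\big(\xi(t_k,q)-v(t_k,q,g_{t_k})\big)dq,\qquad\text{so that }|\delta_k(t)|\le3\delta_* .$$
Inside expectations, a function attached to time $q$ is evaluated at $g_q$.

**Lemma 4.1.** Use the notation of Section 3. Let $\tau-64r\le s<s'$ and $s'+r\le s''\le\tau-r$. Take a grid with origin $s$ that contains $[s,s')$, and write $G_p=G(p,s'')$.

For $p<s'$ put $\gamma_k=G_{p_k}(g_{p_k})$, with $\gamma_{k(p)-1}=0$. For $p>s'$ put $\gamma_k=0$. Treating $\gamma_k$ as a constant, let
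$$w_k(q)=Q_{q,p}\big[(a_p-c_p):(G_p-\gamma_k)\big].$$
Then, for $P\in\mathcal P(s,g)$,
$$\begin{aligned}E_Pu(s')-u(s)={}&\int_s^{s'}\sum_{k\ge k(p)}E_P\big[(\gamma_k-\gamma_{k-1}):\delta_k(p)\big]dp\\&+\int_s^{s''}\sum_{k:\,p_k<s'}E_P\big[w_k(p_{k+1}\wedge s')-w_k(p_k)\big]dp .\end{aligned}\tag{4.1}$$
Moreover, for $p<s'$,
$$\|\gamma_k\|_2\lesssim r^{-1}\|F\|_{(s,g)},\qquad\|G_p(g_p)-\gamma_k\|_2\lesssim r^{-1}(r_k/r)^{1/4}\|F\|_{(s,g)}. \tag{4.2}$$

*Proof.* The bounds (4.2) follow from Lemma 3.2(a,c,d).

Let $P'$ follow $P$ until $s'$ and $Q$ afterwards. Subtracting (3.1) for $Q$ from (3.1) for $P'$ gives
$$E_Pu(s')-u(s)=\int_s^{s''}\Big(E_{P'}[(\alpha_p-c_p):G_p]-w(s)\Big)dp,\qquad w(q)=Q_{q,p}[(a_p-c_p):G_p].$$
For $p>s'$ the integrand is $E_Pw(s')-w(s)$, and we telescope it along the chain of $p$.

For $p<s'$ the integrand is $E_P[(\alpha_p-a_p):G_p]+\sum_kE_P[w(p_{k+1})-w(p_k)]$. Here $w=w_k+\gamma_k:(v(\cdot,p)-c_p)$. Put $R_k=\xi(p_k,p)-v(p_k,p,g_{p_k})$. Since $\xi(\cdot,p)$ is a martingale, the terms containing $v$ contribute
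$$\sum_kE_P[\gamma_k:(R_k-R_{k+1})]=\sum_kE_P[(\gamma_k-\gamma_{k-1}):R_k]-E_P[G_p:(\alpha_p-a_p)].$$
Finally, $\gamma_k-\gamma_{k-1}$ is constant in $p$ on each interval of level $k$. Integrating in $p$ therefore replaces $R_k$ by $\delta_k(p)$. ∎

**Proposition 4.2.** If $\tau-64r\le s<s'\le\tau-2r$ and $P\in\mathcal P(s,g)$, then
$$|E_Pu(s')-u(s)|\lesssim\delta_*\|F\|_{(s,g)} .$$

*Proof.* Let $D$ be the least constant such that the left side is at most $D\|F\|_{(s,g)}$, for all data and all such $s,s',g,P$. It is finite by (3.1) and Lemma 3.1.

Split $[s,s']$ into 64 equal pieces and condition. It then suffices to treat $s'-s\le r$. Apply Lemma 4.1 with $s''=s'+r$ and $c=c^0$. By (4.2), the first integral in (4.1) is $O(\delta_*\|F\|_{(s,g)})$.

In the second integral, condition on $\mathcal F_{p_k}$ and apply the definition of $D$ to the data
$$\big((a_p-c_p):(G_p-\gamma_k),\ p,\ r_k/32\big).$$
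Put $W(p)=r^{-1}(r/(s''-p))^{1/3}$. By Lemma 3.2, the expected norm of these data is at most a constant times

- $\varepsilon W(p)(r_k/r)^{1/4}\|F\|_{(s,g)}$ if $p<s'$;
- $\varepsilon W(p)\|F\|_{(s,g)}$ if $p>s'$.

In the second case only $O(1+\log(r/(p-s')))$ indices $k$ occur. Summing and integrating gives $D\le C\delta_*+C\varepsilon D$. ∎

## 5. A square-summable majorant

From now on we use the grid with origin $0$ and $r_j=2^{-j}$, and we assume $T\ge1$. Put
$$\rho_j=r_j^H,\qquad\kappa=\tfrac1{10}\min(H,1-H),\qquad\vartheta=2^{-(1-H)}.$$
In this section $t\in(0,1)$ is fixed and all levels are at least $j_0=k(t)$. Write $v_j=v(t_j,t,\cdot)$ and $x_j=g_{t_j}(t)$. The function $v_j$ depends only on $g|_{[t_j,t]}$. Since $a$ is Lipschitz,
$$|v_j(g;h)-a_t(g)|\le C_a\,\rho_j\,e^{C\|h\|_2^2}. \tag{5.1}$$
We use (5.1) only to justify limits and finiteness.

The next proposition bounds the fluctuations of $v$ under *all* controls by a quantity whose square sum is controlled along any *one* control.

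**Proposition 5.1.** There are $\nu\in(2,3)$ and functions $m_j(g)\in[0,\infty]$, jointly Borel in $(t,g)$, with the following properties. For every control from $(t_j,g)$, all $k\ge j$ and all $n<\infty$:

- **(M1)** $\|m_k(g_{t_k})\|_\nu+\|v_k(g_{t_k})-v_j(g)\|_\nu\lesssim2^{\kappa(k-j)}m_j(g)$.
- **(M2)** $\|m_{j+1}(g_{t_{j+1}})\|_n+\|v_{j+1}(g_{t_{j+1}})-v_j(g)\|_n\lesssim m_j(g)$.
- **(M3)** $|v_j(g;h)-v_j(g)|\lesssim m_j(g)$ whenever $|h|\le r_j^{-1/2}$.

For every control from $(0,0)$, with $Y_j=v_j(g_{t_j})$:

- **(M4)** $\sum_jE\,m_j(g_{t_j})^2\lesssim\varepsilon^2+\sum_jE|Y_{j+1}-Y_j|^2<\infty$.

In particular, (M2) and (M3) give
$$\|F\|_{(t_j,g),n}\lesssim m_j(g)\quad\text{for the data }(F,\tau,r)=\big(v_{j+3}-v_j(g),\ t_{j+3},\ r_{j+3}\big). \tag{5.2}$$

*Proof.* **Step 1: Poisson averages.** Let $\varphi_j(x)=c_d\rho_j(\rho_j^2+|x|^2)^{-(d+1)/2}$ be the Poisson kernel. For $k\ge j$,
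$$\varphi_j(x+y)\lesssim(1+|y|/\rho_j)^{d+1}\varphi_j(x),\qquad\varphi_k\le2^{Hd(k-j)}\varphi_j. \tag{5.3}$$
Let $n_j$ and $n_j'$ be the centered Gaussian densities with covariances $\Sigma_j$ and $\Sigma_j/2$, where $\Sigma_j=\int_{t_j}^{t_{j+1}}K(t-s)^2c^0(s)\,ds\asymp\rho_j^2I$.

For bounded $\mu\ge0$ and a control from $(t_j,g)$, put $\pi_i=E\,\varphi_i*\mu(x_i)$. We claim that, for $j\le i\le k$,
$$\pi_k\lesssim2^{\kappa(k-j)/2}\pi_j,\qquad \pi_i\lesssim2^{\kappa(k-i)/2}\Big(E\,n_k'*\mu(x_k)+2^{-\kappa(k-j)/2}\|\mu\|_\infty\Big). \tag{5.4}$$

Apply (2.3), with $c=c^0$, to $\varphi_k*\mu(g(t))$ or to $n_k'*\mu(g(t))$. On $[t_l,t_{l+1}]$, $l<k$, the Hessian of the propagated kernel is $O(\rho_l^{-2}\varphi_l)$. By (5.3), this time interval contributes $O(\varepsilon\pi_l)$. Hence $\pi_k\le C\pi_j+C\varepsilon\sum_{j\le l<k}\pi_l$, which gives the first bound.

For the second bound, compare $\varphi_i$ with the Gaussian $n_i*\cdots*n_{k-1}*n_k'$. Both have mass one and width of order $\rho_i$. Convolve their difference with a Gaussian $n$ of width of order $\rho_l$, $l\le i$. The result has $L^1$ norm $O(\rho_i/\rho_l)$ and Hessian $O(\rho_i\rho_l^{-3}\varphi_l)$. To check this, write each kernel minus the Dirac mass as the integral of its semigroup generator, and use $|(-\Delta)^{1/2}\nabla^mn|\lesssim\rho_l^{-m-1}\varphi_l$. Consequently
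$$|\pi_i-E\,n_k'*\mu(x_k)|\lesssim2^{-H(i-j)}\|\mu\|_\infty+\varepsilon\sum_{j\le l<i}2^{-H(i-l)}\pi_l+\varepsilon\sum_{i\le l<k}\pi_l .$$
Multiply by $2^{-\kappa(k-i)/2}$, maximize over $i$, and absorb the two sums. This proves (5.4).

**Step 2: definition of $m_j$.** Let $\bar v_j(x)$ be the value of $v_j$ on the constant curve $x$. Put
$$f_j=n_j*\bar v_{j+1},\qquad V_j(x)=\int|\bar v_{j+1}(x+y)-f_j(x)|^2n_j(y)\,dy .$$
The midpoint and the difference of two independent $n_j$-samples are independent. Hence $V_j=n_j'*\mu_j$, where
$$\mu_j(x)=\tfrac12E|\bar v_{j+1}(x+w/2)-\bar v_{j+1}(x-w/2)|^2\le2\varepsilon^2,\qquad w\sim N(0,2\Sigma_j).$$
For a temporary parameter $\iota>0$ define
$$U_j=\iota+\sum_{k\ge j}2^{-\kappa(k-j)}\varphi_j*\mu_k,\qquad \lambda_j(g)=1+\rho_j^{-1}\sup_{[t_{j+1},t]}\big(r_j|g'|+r_j^2|g''|\big),$$
$$m_j(g)=\lambda_j(g)\,U_j(g(t))^{1/2}.$$
Set $m_j(g)=\infty$ if $g$ is not $C^2$ on $[t_{j+1},t]$.

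The curve $g_{t_{i+1}}-g_{t_i}$ is smooth on $[t_{i+2},t]$, at scale $r_i$. So for every control from $(t_j,g)$,
$$\lambda_k(g_{t_k})\le1+\vartheta^{k-j}\lambda_j(g)+\sum_{j\le i<k}\vartheta^{k-i}Z_i. \tag{5.5}$$
Here $Z_i$ is $\mathcal F_{t_{i+1}}$-measurable, and each of its conditional moments given $\mathcal F_{t_i}$ is bounded.

By (5.4), $\|U_k(x_k)^{1/2}\|_2\lesssim2^{3\kappa(k-j)/4}U_j(x_j)^{1/2}$. By (5.3), the same bound holds in every $L^n$ with $3\kappa/4$ replaced by $(Hd+\kappa)/2$. Interpolation and Hölder's inequality give some $\nu\in(2,3)$ with
$$\|m_k(g_{t_k})\|_\nu\lesssim2^{\kappa(k-j)}\big(1+\vartheta^{k-j}\lambda_j(g)\big)U_j(g(t))^{1/2}. \tag{5.6}$$
For $k=j+1$ this holds in every $L^n$. This proves the parts of (M1) and (M2) that concern $m$.

**Step 3: bounds for $v$.** Let $A$ be the least constant such that $\|v_k(g_{t_k})-v_j(g)\|_2\le A2^{\kappa(k-j)}m_j(g)$ for all $j\le k$, all $g$ and all controls. It is finite because $\iota>0$.

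If $|h|\le r_j^{-1/2}$, then (2.1) gives
$$v_j(g;h)-v_j(g)=\sum_{k\ge j}E^Q\big[(\mathcal E^h_{t_j,t_{k+1}}-\mathcal E^h_{t_j,t_k})(v_{k+1}-v_j(g))\big]=O(A\,m_j(g)).$$
Put $D_k=v_k-N^{c^0}_{t_k,t_{k+1}}v_{k+1}$. Apply (3.1) and Lemma 3.1 to the data in (5.2) at level $k$, whose norm is $O(Am_k(g))$. We obtain
$$|D_k(g;h)|\lesssim\varepsilon A\,m_k(g)\qquad\text{for }|h|\le\theta r_k^{-1/2}. \tag{5.7}$$
By (5.1),
$$v_j=N^{c^0}_{t_j,t}a_t+\sum_{k\ge j}N^{c^0}_{t_j,t_k}D_k. \tag{5.8}$$

Compare (5.8) at $g$ and at the constant curve $\bar g=g(t)$. The first term has the same value at both curves. For $k>j$, (D2) gives $g-\bar g=\mathcal Kh$ on $[t_k,t]$, with $h$ supported in $[t_{k-1},t]$ and $|h|\lesssim\vartheta^{k-j}\lambda_j(g)r_k^{-1/2}$.

If $\vartheta^{k-j}\lambda_j(g)$ is small, apply the Schwarz lemma at $\bar g$, using (2.1), (5.6) and (5.7). Otherwise, and for $k=j$, bound the two values separately. In both cases the $k$th term changes by $O(\varepsilon A(2^\kappa\vartheta)^{k-j}m_j(g))$. Summing gives the first bound below. The second follows from it and from $v_j=D_j+N^{c^0}_{t_j,t_{j+1}}v_{j+1}$:
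$$|v_j(g)-\bar v_j(g(t))|\lesssim\varepsilon A\,m_j(g),\qquad|v_j(g)-f_j(g(t))|\lesssim\varepsilon A\,m_j(g). \tag{5.9}$$

Differentiating the Gaussian density gives
$$\rho_j|\nabla f_j|+\rho_j^2|\nabla^2f_j|\lesssim V_j^{1/2}\lesssim U_j^{1/2}. \tag{5.10}$$
Write $f_{j+1}-f_j=(f_{j+1}-n_j*f_{j+1})+n_j*(f_{j+1}-\bar v_{j+1})$. Then (5.3), (5.9) and (5.10) give
$$|f_{j+1}-f_j|\lesssim(1+\varepsilon A)U_j^{1/2}. \tag{5.11}$$
By (5.9)–(5.11), $\|v_{j+1}(g_{t_{j+1}})-v_j(g)\|_n\lesssim(1+\varepsilon A)m_j(g)$. Summing these increments with (5.6) gives (M1) with the factor $1+\varepsilon A$.

Thus $A\lesssim1+\varepsilon A$, so $A\lesssim1$ uniformly in $\iota$. Let $\iota\downarrow0$. This proves (M1)–(M3).

**Step 4: the energy bound.** Take a control from $(0,0)$. By (5.3), (5.10) and (5.11), the function $y\mapsto|f_{j+1}(y)-f_j(x_j)|^2$ has Hessian bounded by $C\rho_j^{-2}(1+|y-x_j|/\rho_j)^{d+3}U_j(x_j)$. By (2.3), its conditional expectation at $y=x_{j+1}$ differs from its Gaussian average by $O(\varepsilon U_j(x_j))$. Together with (5.9), this gives
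$$E\,V_j(x_j)\lesssim E|Y_{j+1}-Y_j|^2+\varepsilon E\,m_j^2. \tag{5.12}$$

For $i<j$, (5.3) and the first bound in (5.4) give $E[Z_i^2\,\varphi_j*\mu(x_j)]\lesssim2^{\kappa(j-i)/2}E\,\varphi_i*\mu(x_i)$. Now use (5.5) and then the second bound in (5.4):
$$\begin{aligned}E\,m_j^2&\lesssim\sum_{k\ge j}\sum_{i\le j}2^{-\kappa(k-j)}(2^{\kappa/2}\vartheta)^{j-i}E\,\varphi_i*\mu_k(x_i)\\&\lesssim\sum_{k\ge j}2^{-\kappa(k-j)/2}\big(E\,V_k(x_k)+\varepsilon^22^{-\kappa(k-j_0)/2}\big).\end{aligned}$$
Sum over $j$, insert (5.12), and absorb the term with the factor $\varepsilon$. All sums are finite by (5.1). This proves (M4). ∎

## 6. Summation over scales

**Proposition 6.1.** $\delta_*\le2\eta$.

Take any $(s,s',g,P)$ in the definition of $\delta_*$. Absorb $g$ into $a$, shift time and rescale. We may then assume $s=0$, $s'=1$ and $g=0$. All expectations in this section are under $P$.

For $0\le j<k(t)$ put $t_j=0$. This extends $\delta_j(t)$ and $Y_j(t)=v(t_j,t,g_{t_j})$ to all $j\ge0$. We must bound the constant $\delta_0$. Write $E_j=E[\,\cdot\mid\mathcal F_{t_j}]$, write $m_j(t)$ for the majorant with target $t$ evaluated at $g_{t_j}$, and put
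$$\Delta_j(t)=E_j[Y_{j+1}(t)-Y_j(t)].$$
For arrays $A_j(t)$ define
$$[A]^2=\int_0^1\sum_{j\ge k(t)}E|A_j(t)|^2dt,\qquad S(A)^2=\int_0^1\sum_{j\ge0}E|A_{j+1}(t)-A_j(t)|^2dt .$$
Put $\mathfrak m=[m]+\varepsilon$.

The quantities $\mathfrak m$, $S(Y)$ and $S(\delta)$ are finite. For the first two, use (5.1) and (M4). For the third, take $t$ uniform on $(0,1)$. By (5.1), $\delta_j(t)$ is then within $O_a(\rho_j)$ of the bounded martingale obtained by conditioning $\alpha_t-a(t,X_t)$ on $I_j(t)$ and $\mathcal F_{t_j}$.

**Lemma 6.2.** Let $A_j(t)$ be $\mathcal F_{t_j}$-measurable matrices with $|A_j(t)|\le A_*$. Uniformly in $n$,
$$\Big|\int_0^1\sum_{j<n}E[A_j:\Delta_j]\,dt\Big|\lesssim A_*\delta_*(\mathfrak m+\mathfrak m^2)+\big(A_*S(\delta)+\delta_*S(A)\big)\mathfrak m .$$

*Proof.* Only levels $j\ge k(t)$ contribute.

**Step 0: two auxiliary arrays.** For a point $s=p_k$ of the chain of $p$, put
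$$\hat m(s,p)=m_k(p)+\sum_{l\ge k}2^{-(l-k)/4}E\big[|\xi(p_l,p)-\xi(s,p)|^2\,\big|\,\mathcal F_s\big]^{1/2}.$$
Martingale orthogonality gives $\int_0^1\sum_kE\,\hat m(p_k,p)^2dp\lesssim\mathfrak m^2$. For $l>j$ define
$$\beta_{j,j}(t)^2=\frac1{r_j}\int_{t_j}^t\Big(\frac{p-t_j}{r_j}\Big)^{1/2}\hat m(t_j,p)^2dp,\qquad\beta_{j,l}(t)^2=\frac1{r_l}\int_{t_l}^{t_{l+1}}\hat m(t_j,p)^2dp .$$
By Fubini's theorem, the integral of either square over a grid interval $[s+r_j,s+2r_j)$ is at most
$$C\int_s^{s+2r_j}\Big(\frac{p-s}{r_j}\Big)^{1/2}\hat m(s,p)^2dp .$$
For fixed $(s,p)$ these weights have bounded sum over $j$. Hence
$$[\beta_{\cdot,\cdot+i}]\lesssim\mathfrak m\quad\text{uniformly in }i\ge0. \tag{6.1}$$

For $p\in(t_j,t)$, let $k_0$ be the level at which the chain of $p$ equals $t_j$. Define
$$\zeta_j(t)=\frac1{r_j}\int_{t_j}^{t_{j+1}}\sum_{k\ge k_0}2^{-(k-k_0)/4}\big(E_j|\delta_k(p)-\delta_j(t)|^2\big)^{1/2}dp .$$
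We claim that
$$[\zeta]\lesssim S(\delta). \tag{6.2}$$

Put $d_i'(p)=|\delta_{i+1}(p)-\delta_i(p)|$, $d_i''(p)=|\delta_i(p)-\delta_i(p-r_i)|1_{p\ge r_i}$, and $d_i=d_i'+d_i''$. Adjacent intervals have equal or adjacent parents, and each adjacent pair of parents arises from exactly one such pair. So in $L^2(dp\otimes P)$,
$$\|d''_{i+1}\|\le2\|d'_i\|+2^{-1/2}\|d''_i\|,\qquad\text{whence}\qquad\sum_i\|d_i\|^2\lesssim S(\delta)^2 .$$

Pass from $I_j(t)$ to $I_{k_0}(p)$ through the intervals $[t_j+r_i,t_j+2r_i)$, $j\le i\le k_0$. Each is a child of the left neighbour of the previous one, and step $i$ is needed only when $p-t_j<r_i$. Then descend from $I_{k_0}(p)$ to $I_k(p)$. Since $2^{k_0-j}\asymp r_j/(p-t_j)$, Cauchy–Schwarz gives
$$\zeta_j(t)\lesssim\sum_{i\ge j}2^{-(i-j)/4}\Big(\frac1{r_j}\int_{t_j}^{t_j+2r_j}E_j\,d_i(p)^2dp\Big)^{1/2}.$$
This proves (6.2).

**Step 1: the leading term of $\Delta_j$.** Fix $t$ and $j$, and condition on $\mathcal F_{t_j}$. Apply Lemma 4.1 to the data (5.2), with
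$$s=t_j,\qquad s'=t_{j+1},\qquad s''=t_{j+2},\qquad c_p=v(t_j,p,g_{t_j}).$$
We claim that
$$\Delta_j(t)=\delta_j(t):\int_{t_j}^{t_{j+1}}E_jG_p(g_p)\,dp+O\big(m_j(t)\,(\zeta_j(t)+\delta_*\beta_{j,j}(t))\big). \tag{6.3}$$
Here $\delta_j$ is contracted with the two derivative indices of $G_p$.

In the first integral of (4.1), replace $\delta_k(p)$ by $\delta_j(t)$. The sum over $k$ then telescopes to the main term. By (4.2), the error is $O(m_j\zeta_j)$.

In the second integral, condition on $\mathcal F_{p_k}$ and apply Proposition 4.2 to the data $(w_k(p_{k+2}),\,p_{k+2},\,r_k/32)$. Note that $r_k/32\le r/4$. Lemma 3.3 for the control $Q$ bounds $|w_k(p_{k+2})(g;h)|$, uniformly in the relevant $h$, by a product of two factors. Let $1/\nu+1/\nu^*=1/2$. Under any control from $(t_j,g_{t_j})$:

- by Lemma 3.2 and (5.2), the factor $L$ has $L^{\nu^*}$ norm $O(W(p)(r_k/r)^{1/4}m_j(t))$ if $p<s'$, and $O(W(p)m_j(t))$ if $p>s'$;
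- by (M1) with target $p$, the other factor has $L^\nu$ norm $O(2^{\kappa(k-k_0)}\hat m(t_j,p))$.

Here $W(p)=r^{-1}(r/(s''-p))^{1/3}$ as before. After summing over $k$, the second integral is at most a constant times
$$\delta_*\,m_j(t)\int_s^{s''}W(p)\Big(1+\frac r{|p-s'|}\Big)^{\kappa}\hat m(t_j,p)\,dp\lesssim\delta_*\,m_j(t)\,\beta_{j,j}(t).$$
The last step is Cauchy–Schwarz. This proves (6.3).

**Step 2: replacing one derivative by a translation.** For a profile $c'$ put $\Phi^{c'}_q=N^{c'}_{q,t_{j+2}}v_{j+2}$. Then $G_p=\frac12\partial_{K_p}^2\Phi^c_p$. For $p\in(t_j,t_{j+1})$ write
$$K_p=K(t-p)\,\mathbf 1+\ell,\qquad\text{so that }\ell(t)=0,$$
where $\mathbf 1$ is the constant curve. We claim that
$$E_j\big|\partial_\ell\partial_{K_p}\Phi^c_p(g_p)\big|\lesssim r_j^{-1}m_j(t)\sum_{k\ge j+2}2^{-\kappa(k-j)}\beta_{j,k}(t). \tag{6.4}$$

As in (5.8),
$$\Phi^c_p=N^c_{p,t}a_t+\sum_{k\ge j+2}N^c_{p,t_k}D^c_k,\qquad D_k^c=v_k-N^c_{t_k,t_{k+1}}v_{k+1}.$$
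By (5.1), the series can be differentiated termwise. The first term depends only on $g(t)$, so $\partial_\ell$ annihilates it.

The $k$th term depends only on $g|_{[t_k,t]}$. On this interval (D2) gives $K_p=\mathcal Kh_1$ and $\ell=\mathcal Kh_2$, where
$$|h_1|\lesssim r_j^{-1}1_{[t_{j+1},t]},\qquad|h_2|\lesssim r_j^{-1/2}\vartheta^{k-j}r_k^{-1/2}1_{[t_{k-1},t]} .$$
For $|h|\le\theta r_k^{-1/2}$, equation (3.1) and Lemma 3.3 with $\gamma=0$ give
$$|D^c_k(g;h)|\lesssim\frac{m_k(g)}{r_k}\int_{t_k}^{t_{k+1}}\Big(\frac{r_k}{t_{k+1}-q}\Big)^{1/3}R(q,g)\,dq .$$
Here $R(q,g)$ is the sum in Lemma 3.3, for the control $Q$ from $(t_k,g)$ and the chain of $q$.

Under any control from $(t_j,g_{t_j})$, (M1) gives
$$\|m_k\|_\nu\lesssim2^{\kappa(k-j)}m_j(t),\qquad\|R(q,g_{t_k})\|_\nu\lesssim\Big(\frac{r_j}{q-t_k}\Big)^\kappa\hat m(t_j,q).$$
So the bound for $D^c_k$ has $L^{\nu/2}$ norm $O(2^{2\kappa(k-j)}m_j\beta_{j,k})$. Since $\nu/2>1$, Hölder's inequality absorbs the weight in (2.1). Cauchy's estimate along $h_1$ and $h_2$ supplies the factor $r_j^{-1}\vartheta^{k-j}$. This proves (6.4).

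By (6.1), (6.2) and Cauchy–Schwarz, the errors in Steps 1 and 2 contribute $O\big(A_*\mathfrak m(S(\delta)+\delta_*\mathfrak m)\big)$ to the sum in the lemma.

**Step 3: the translation derivative averages out.** Put
$$B_j=A_j(t)\otimes\delta_j(t),\qquad B_*=3A_*\delta_*,\qquad\mathcal D=r_j^{H+1/2}\partial_{\mathbf 1}\partial_{K_p}.$$
Then $S(B)\lesssim A_*S(\delta)+\delta_*S(A)$. Since $K(t-p)\lesssim r_j^{H-1/2}$, it remains to bound $E[B_j\cdot\mathcal D\Phi^c_p(g_p)]$ uniformly in $p\in(t_j,t_{j+1})$. The dot denotes full contraction.

We first record a derivative estimate. Let $i\le j$ and $q\in[t_i,t_{i+1}]$. Let $q_1,\dots,q_k\in[t_i,t_{j+1}]$ with $0\le k\le4$. For any profile $c'$,
$$\big|\mathcal D\,\partial_{K_{q_1}}\cdots\partial_{K_{q_k}}\Phi_q^{c'}(g)\big|\lesssim2^{-H(j-i)}\prod_l(t-q_l)^{-1/2}\,\big(N^{c'}_{q,t_{j+1}}m_{j+1}^2(g)\big)^{1/2}. \tag{6.5}$$

To prove it, note that (M2), (M3), (2.1) and Cauchy's estimate give $|r_j^{1/2}\partial_{K_p}\Phi^{c'}_{t_{j+1}}(g;h)|\lesssim m_{j+1}(g)$ for $|h|\le\theta r_j^{-1/2}$. By (D2), the remaining directions are represented on $[t_{j+2},t]$ as follows:

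- the curve $\mathbf 1$ by some $h$ with $|h|\lesssim r_i^{-H-1/2}1_{[t_{i+1},t]}$;
- the curve $K_{q'}$, for $q'\in[t_l,t_{l+1}]$, by some $h$ with $|h|\lesssim r_l^{-1}1_{[t_{l+1},t]}$.

Now (2.1) and Cauchy's estimate give (6.5).

The same bound holds for $k=2$ and $q_1=q_2\in(t_{j+1},t_{j+2})$, with the product replaced by $r_j^{-1}(r_j/(t_{j+2}-q_1))^{1/3}$. For this, start from Lemma 3.2(a) for the data (5.2) at level $j+1$.

For $j_0\le i\le j$, where $j_0=k(t)$, define an $\mathcal F_{t_i}$-measurable profile and a random tensor:
$$c_i(q)=\begin{cases}\xi(t_i,q),&q<p,\\ v(t_i,q,g_{t_i}),&q\ge p,\end{cases}\qquad\Theta_i=\mathcal D\Phi^{c_i}_{t_i}(g_{t_i}).$$
Put $\omega_i=2^{-(H-\kappa)(j-i)}$. By (6.5) and (M1),
$$|\Theta_i|\lesssim\omega_i\,m_i(t). \tag{6.6}$$
Let $\Theta'_i=\mathcal D\Phi^{c_i}_q(g_q)$ at $q=t_{i+1}\wedge p$. Then $\Theta_j'=\mathcal D\Phi^c_p(g_p)$. We compare $\Theta_i'$ with $\Theta_i$ and with $\Theta_{i+1}$.

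By (2.3),
$$E_i\Theta_i'-\Theta_i=\frac12\int_{t_i}^{t_{i+1}\wedge p}E_i\big[(\alpha_q-\xi(t_i,q)):\Gamma_q\big]dq,\qquad\Gamma_{q'}=\mathcal D\partial^2_{K_q}\Phi^{c_i}_{q'}(g_{q'}).$$
By (2.3) and (6.5), an increment of $\Gamma$ over time $\rho$ has conditional $L^2$ norm $O((\rho/r_i)^{1/2}r_i^{-1}\omega_im_i)$. Telescope $\Gamma_q$ along the chain of $q$ and condition, as in the proof of Lemma 3.3. The integrand is then $O(r_i^{-1}\omega_im_i\,\hat m(t_i,q))$, so
$$|E_i\Theta'_i-\Theta_i|\lesssim\omega_i\,m_i\,\beta_{i,i}. \tag{6.7}$$

For $i<j$, the tensors $\Theta_{i+1}$ and $\Theta_i'$ differ only in their profile. Formula (2.3) for two Gaussian controls gives
$$\Theta_{i+1}-\Theta_i'=\frac12\int_{t_{i+1}}^{t_{j+2}}(c_{i+1}-c_i)(q):\mathcal D\partial^2_{K_q}\Phi^{c^{(q)}}_{t_{i+1}}(g_{t_{i+1}})\,dq,$$
where $c^{(q)}$ equals $c_{i+1}$ before $q$ and $c_i$ after $q$. By (M1) and the definition of $\hat m$,
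$$\big(E_i|c_{i+1}(q)-c_i(q)|^2\big)^{1/2}\lesssim\Big(\frac{r_i}{q-t_{i+1}}\Big)^{1/4}\hat m(t_i,q).$$
Use (6.5) and its variant, with Cauchy–Schwarz on each interval $[t_l,t_{l+1}]$. This gives
$$E_i|\Theta_{i+1}-\Theta'_i|\lesssim\omega_i\,m_i\sum_{l=i+1}^{j+1}\beta_{i,l}. \tag{6.8}$$

Finally, telescope $E[B_i\cdot\Theta_i]$ from $j_0$ to $j$, using (6.6)–(6.8):
$$|E[B_j\cdot\Theta'_j]|\lesssim B_*\omega_{j_0}m_{j_0}+\sum_{i=j_0}^j\omega_i\,E\Big[|B_{i+1}-B_i|\,m_{i+1}+B_*\,m_i\sum_{l=i}^{j+1}\beta_{i,l}\Big].$$
The weights $\omega_i$ decay geometrically in $j-i$. Sum over $j$, integrate in $t$, and use (6.1). The total is $O\big(B_*(\mathfrak m+\mathfrak m^2)+S(B)\mathfrak m\big)$, which proves the lemma. ∎

*Proof of Proposition 6.1.* For every grid interval $I$ of level $j$,
$$E_j\int_I(\delta_{j+1}-\delta_j)\,dt=-\int_I\Delta_j\,dt. \tag{6.9}$$
Expand $|\delta_{j+1}|^2-|\delta_j|^2$, sum over $j$, and apply Lemma 6.2 with $A=\delta$:
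$$S(\delta)^2\lesssim\delta_*^2(1+\mathfrak m)^2+\delta_*S(\delta)\mathfrak m .$$
Hence $S(\delta)\lesssim\delta_*(1+\mathfrak m)$.

Do the same with $A_j=Y_j(t)-c^0(t)$, using $A_*=\varepsilon$ and $\delta_*\le2\varepsilon$:
$$S(Y)^2\lesssim\varepsilon^2(1+\mathfrak m)^2+\varepsilon S(Y)\mathfrak m .$$
Hence $S(Y)\lesssim\varepsilon(1+\mathfrak m)$. By (M4), $\mathfrak m\lesssim\varepsilon+S(Y)$. Since $\mathfrak m$ is finite and $\varepsilon$ is small, we conclude that $\mathfrak m\lesssim\varepsilon$ and $S(\delta)\lesssim\delta_*$.

Now sum (6.9) and use (5.1):
$$\delta_0=\int_0^1E[\alpha_t-a(t,X_t)]\,dt+\lim_{n\to\infty}\int_0^1\sum_{j<n}E\Delta_j\,dt .$$
Lemma 6.2 with constant $A$ gives $|\delta_0|\le\eta+C\varepsilon\delta_*$. The choice of $(s,s',g,P)$ was arbitrary, so $\delta_*\le\eta+C\varepsilon\delta_*$. ∎

## 7. Proofs of the theorems

**Proof of Theorem 3.** Let $s_k=\tau-2^{-k}(\tau-s)$ and $u(p)=Q_{p,\tau}F$. Apply Propositions 4.2 and 6.1 on $[s_k,s_{k+1}]$, with $r=(\tau-s_k)/4$. This gives
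$$|E_Pu(s_{k+1})-E_Pu(s_k)|\lesssim\eta\sup_{g,\ \|h\|_2\le1}|F(g;h)| .$$
Since $F$ is Lipschitz, $|E_PF(g_\tau)-E_Pu(s_n)|\le C2^{-\gamma n}$, with $C$ and $\gamma>0$ independent of $a$. Choose $n$ of order $1+|\log\eta|$. ∎

**Proof of Theorem 1.** *Existence.* Suppose $a$ and $a^{-1}$ are bounded and $b=0$. Mollify $a$ in $x$ to obtain Lipschitz coefficients $a_n$. The corresponding pairs $(X^n,M^n)$ are tight by Kolmogorov's criterion. Since $a_n\to a$ locally uniformly, every limit solves (1.1). Girsanov's theorem adds a bounded drift.

*Small oscillation.* Suppose $b=0$, $|a-c^0|\le\varepsilon$, and $a$ is uniformly continuous in $x$, uniformly in $t$. Then $|a_n-c^0|\le\varepsilon$ and $\eta_n=\|a_n-a\|_\infty\to0$. By Theorem 3, every solution started from $(s,g)$ satisfies
$$EF(g_\tau)=\lim_nQ^n_{s,\tau}F(g),\qquad F\in\mathcal T_\tau .$$
The class $\mathcal T_\tau$ contains the sines and cosines of finite sums $\sum_ly_l\cdot g(t_l)$ with $t_l\ge\tau$. So the law of $g_\tau|_{[\tau,T]}$ is a Borel function of $(s,g|_{[s,T]})$ that does not depend on the solution.

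The conditional law of a solution given $\mathcal F_s$ is a solution from $(s,g_s)$. Thus $g_s|_{[s,T]}$ is a Markov process with prescribed transition kernels. Since $X_s=g_s(s)$, the law of $X$ is unique.

The path of $X$ determines the driving path, because $\mathcal K$ is injective. Girsanov's theorem therefore extends well-posedness, with Borel dependence on $(s,g)$, to bounded drifts.

*Localization.* We follow [SV, §6.6]. For $x_0\in\mathbb R^d$ take $c^0=a(\cdot,x_0)$, and choose a closed ball around $x_0$ on which $|a-c^0|\le\varepsilon$. Compose $a$ and $b$ with the projection onto this ball. The resulting equation is well posed from every $(s,g)$ by the previous step. Choose a locally finite family of such balls whose concentric half-balls cover $\mathbb R^d$.

Put $\tau_0=0$. Select the first ball whose half-ball contains $X_{\tau_n}$, and let $\tau_{n+1}$ be the next exit time from that ball, capped at $T$. Given $\mathcal F_{\tau_n}$, follow the solution until $\tau_{n+1}$ and continue with the localized equation. This produces a solution of the localized equation from $(\tau_n,g_{\tau_n})$, where the forward curve now includes the drift. Its law is prescribed.

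By induction, the law up to each $\tau_n$ is unique. By continuity of paths, $\tau_n=T$ eventually. ∎

**Proof of Theorem 2.** By the stochastic Fubini theorem, property 1 is equivalent to $X_t-g(t)=\int_0^tK(t-s)\,dM_s$ for almost every $t$. We show that, under property 1, the left side in property 2 converges to $c_H(\langle M\rangle_t-\langle M\rangle_s)$.

By stopping, assume that $M$ and $\langle M\rangle$ are bounded. The curve $g$ does not contribute, because it is $C^1$ and $H<1$. Put $k=K(\cdot+1)-K\in L^2(\mathbb R)$ and $k_h=h^{-1/2}k(\cdot/h)$. The increment of $X-g$ over $[u,u+h]$, divided by $h^H$, is $(k_h*dM)(u)$. Since
$$E\int|k_h*dM|^2du\le\|k\|_2^2\,E\operatorname{tr}\langle M\rangle_T,$$
it suffices to treat $k\in C_c^1$.

For such $k$, put $R_h(p,q)=\int_s^tk_h(u-p)k_h(u-q)\,du$. By Itô's formula, $\int_s^t(k_h*dM)^{\otimes2}du$ equals $\int R_h(p,p)\,d\langle M\rangle_p$ plus stochastic integrals with integrand $\int_0^pR_h(p,q)\,dM_q$. The first term tends to $\|k\|_2^2(\langle M\rangle_t-\langle M\rangle_s)$.

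The function $R_h(p,\cdot)$ has uniformly bounded variation and is supported within $O(h)$ of $p$. So the integrand is bounded by a constant times the modulus of continuity of $M$ at scale $h$. The stochastic integrals therefore tend to zero in $L^2$.

Thus, given property 1, property 2 is equivalent to $\langle M\rangle=\int a(s,X_s)\,ds$. In that case $K*dM$ has a continuous version, and (1.1) holds for all $t$. The last assertion follows from Theorem 1 after conditioning on $\mathcal F_0$. ∎
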